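# Koszul modules split in degree n−3, and the Chen ranks of Kähler groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aprodu, Farkas, Papadima, Raicu and Weyman proved that a Koszul module $W(V,K)$ with empty projective resonance vanishes in degrees $\ge n-3$, where $n=\dim V$. We remove the hypothesis. In degrees $\ge n-3$, every Koszul module is a direct sum with one summand for each connected component of its resonance. We compute the summands for two classes of linear components. This determines the Chen ranks $\theta_q$, $q\ge b_1-1$, of every Kähler group and every 1-formal quasi-projective group, and proves a conjecture of Aprodu, Farkas, Raicu and Suciu in effective form. We also disprove their generic vanishing conjecture for all $n=2^k+1\ge 9$.

## 1. Introduction

Let $V$ be a complex vector space of dimension $n\ge3$, let $K\subseteq\bigwedge^2V$, and put $S=\operatorname{Sym}V$. Write $\delta_i$ for the Koszul differentials. The *Koszul module*
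$$W=W(V,K)=\operatorname{coker}\Big(\textstyle\bigwedge^3V\otimes S(-1)\xrightarrow{\delta_3}(\bigwedge^2V/K)\otimes S\Big)\cong\ker\delta_1/\delta_2(K\otimes S)$$
is graded so that it is generated in degree $0$. Its support in $\mathbb P(V^\vee)$ is the *projective resonance* $\mathbf R$. This is the union of the lines $\mathbb P\langle a,b\rangle$ with $0\ne a\wedge b\in K^\perp$ [PS15]. Its scheme structure is given by $\operatorname{Ann}W$.

For a subspace $A\subseteq V^\vee$, let $K_A$ be the image of $K$ in $\bigwedge^2A^\vee$. Then $W(A):=W(A^\vee,K_A)$ is a quotient of $W$. We call $A$

- *isotropic* if $K_A=0$;
- *symplectic* if $K_A$ is spanned by a nondegenerate form on $A$;
- *separable* [AFRS24] if $K^\perp\cap(A\wedge V^\vee)\subseteq\bigwedge^2A$.

### Previous results

The Main Theorem of [AFPRW22] states that
$$\mathbf R=\emptyset\quad\Longrightarrow\quad W_q=0\ \text{ for all }q\ge n-3. \tag{1}$$
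The bound is sharp when $\dim K=2n-3$. Versions in positive characteristic are proved in [AFPRW19] and [RV].

Suppose that the irreducible components of $\mathbf R$ are linear spaces $\mathbb PA_1,\dots,\mathbb PA_k$. The natural extension of (1) is
$$\dim W_q=\sum_t\dim W(A_t)_q. \tag{2}$$
Following work of Cohen and Schenck [CS], formula (2) was proved in [AFRS24, Theorem 1.2] when the $A_t$ are separable, but only for $q\gg0$.

The strongest extension of (1) known to me is [AFRS25, Theorem 1.1]. It gives (2) for $q\ge n-3$ when all the $A_t$ are both separable and isotropic. That paper also computes $\dim W_q$ for $q\ge n-3$ when $\mathbb PK^\perp$ meets the Grassmannian in a finite scheme. In [AFRS26], the hypotheses of the first result are verified for all hyperplane arrangements.

The resonance components of a Kähler group are symplectic, so these effective results do not apply to fibred compact Kähler manifolds. It is conjectured in [AFRS24, §7] that the projective resonance of every Kähler group is reduced and that the corresponding Chen ranks formula holds. This is proved there, for $q\gg0$, for certain Kodaira fibrations.

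### New results

The first result has no hypothesis on $K$.

**Theorem A.** *For every $K\subseteq\bigwedge^2V$ there is a canonical decomposition of graded $S$-modules*
$$W_{\ge n-3}=\bigoplus_Z W^Z .$$
*Here $Z$ runs over the connected components of $\mathbf R$, and $W^Z$ has projective support $Z$.*

Statement (1) is the case of an empty sum, so the bound $n-3$ is optimal. If $Z$ is a union of connected components, we write $W^Z$ for the corresponding sum.

Call a subspace $A\subseteq V^\vee$ of dimension at least $2$ *tame* if one of the following holds:

- **(i)** $A$ is separable.
- **(ii)** $A$ is isotropic or symplectic, and $A^\perp\subseteq V$ annihilates the localization of $W$ at every nonzero point of $A$.

When $\mathbb PA\subseteq\mathbf R$, the annihilation condition says that $\mathbb PA$ is a reduced connected component of $\mathbf R$.

**Theorem B.**

(a) *If $A$ is tame, then $Z=\mathbf R\cap\mathbb PA$ is open and closed in $\mathbf R$, and $W^Z\to W(A)_{\ge n-3}$ is an isomorphism. Nothing is assumed about the rest of $\mathbf R$.*

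(b) *If the irreducible components of $\mathbf R$ are $\mathbb PA_1,\dots,\mathbb PA_k$ with all $A_t$ tame, then*
$$W_q\longrightarrow\bigoplus_tW(A_t)_q$$
*is bijective for $q\ge n-3$ and surjective for $q=n-4$.*

Case (i) removes the isotropy hypothesis from [AFRS25, Theorem 1.1] and makes [AFRS24, Theorem 1.2] effective. Case (ii) gives the following application.

The Chen ranks $\theta_q(G)$ of a group $G$ are the ranks of the lower central series quotients of $G/G''$. A *pencil* on $X$ is a surjective morphism $f:X\to C_f$, with connected general fibre, onto a smooth curve with $\chi(C_f)<0$. Pencils are taken up to isomorphism of the target.

**Theorem C.** *Let $X$ be a connected compact Kähler manifold, or a smooth connected quasi-projective variety with 1-formal fundamental group. Let $G=\pi_1(X)$ and assume $b_1(G)\ge3$. Then the projective resonance of $G$ is reduced, and*
$$\theta_q(G)=\sum_{\text{pencils }f}\theta_q\big(\pi_1(C_f)\big)\qquad\text{for all }q\ge b_1(G)-1 .$$
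*In particular, if $X$ is compact Kähler and has $h_g$ pencils of genus $g$, then in this range*
$$\theta_q(G)=\sum_{g\ge2}h_g\left[(q-1)\binom{2g+q-2}{q}-\binom{2g+q-3}{q-2}\right].$$

This proves the conjecture of [AFRS24] with an explicit range. The case without pencils follows from [AFPRW22], and the case of arrangement complements is the main theorem of [AFRS26].

Finally we ask whether (1) improves when $K$ is larger. For $2n-3\le m\le\binom n2$, let $q(n,m)$ be the least $q\ge0$ such that $W_q=0$ whenever $\dim K=m$ and $\mathbf R=\emptyset$. This is the function considered in [PS15] and [AFPRW22, §2.2].

**Theorem D.**

(a) $q(n,m)=\min\{n-3,\binom n2-m\}$.

(b) *If $n\ge5$ is odd, $\dim K=2n-2$ and $\mathbf R=\emptyset$, then*
$$\dim W_{n-4}\equiv\binom{2n-5}{n-4}\pmod 2 .$$
*Consequently, if $n=2^k+1\ge5$, then $W_{n-4}\neq0$ for every $K$ of dimension $2n-2$.*

Part (a) is elementary. Part (b) gives infinitely many counterexamples to [AFRS25, Conjecture 1.7], which predicts $W_{n-4}=0$ for general $K$ of dimension $2n-2$ when $n\ge6$. In that paper the nonvanishing was proved for $n=5$ and suggested by computer experiments for $n=9$.

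The starting point is the spectral sequence of Voisin [Vo] and [AFPRW22]. We apply it to a complex that is not exact, and use the fact that its hypercohomology is local around the base locus. Each local term can then be computed by its own degeneration.

## 2. The splitting theorem

In this section we also allow $n=2$, and $q$ is always nonnegative.

Let $\mathbf G$ be the Grassmannian of 2-planes $P\subseteq V^\vee$. Let $\mathcal Q$ be the tautological quotient of $V\otimes\mathcal O$, with fibre $P^\vee$, and put $\mathcal O(1)=\det\mathcal Q$. Let $B\subseteq\mathbf G$ be the base scheme of $K\subseteq H^0(\mathcal O(1))$. Then $\mathbf R$ is the union of the lines $\mathbb PP$ with $P\in B$.

Let $\mathcal K$ be the Koszul complex of $K\otimes\mathcal O\to\mathcal O(1)$, with terms
$$\mathcal K^{-i}=\textstyle\bigwedge^iK\otimes\mathcal O(1-i),\qquad i\ge0 .$$
Its cohomology sheaves $\mathcal H^{-i}$ are annihilated by the ideal of $B$. In particular, $\mathcal K$ is exact off $B$.

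By [AFPRW22, §3.2], we have $S=H^0(\operatorname{Sym}\mathcal Q)$ and
$$W_q=\operatorname{coker}\big(K\otimes H^0(\operatorname{Sym}^q\mathcal Q)\to H^0(\operatorname{Sym}^q\mathcal Q\otimes\mathcal O(1))\big). \tag{3}$$
So the inclusion $\mathcal K^0\subseteq\mathcal K$ induces an $S$-linear map
$$\rho:W\longrightarrow\mathbb H^0(\mathbf G,\mathcal K\otimes\operatorname{Sym}\mathcal Q).$$

We use Bott's theorem in the following form. Attach to $\operatorname{Sym}^q\mathcal Q\otimes\mathcal O(r)$ the sequence
$$(q+r-1,\ r-2,\ -3,\ -4,\ \dots,\ -n). \tag{4}$$
If two entries agree, all cohomology vanishes. Otherwise the cohomology lies in a single degree, namely the number of pairs of entries that appear in increasing order.

**Lemma 2.1.** *For every $K$, the map $\rho$ is bijective in degrees $q\ge n-3$ and surjective in degree $n-4$.*

*Proof.* Consider the spectral sequence
$$E_1^{-i,j}=\textstyle\bigwedge^iK\otimes H^j(\operatorname{Sym}^q\mathcal Q\otimes\mathcal O(1-i))\ \Longrightarrow\ \mathbb H^{j-i}(\mathcal K\otimes\operatorname{Sym}^q\mathcal Q).$$
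The sequence (4) is $(q-i,-1-i,-3,\dots,-n)$. For $i=0,1$ only $j=0$ occurs, and $E_2^{0,0}=W_q$ by (3). For $2\le i\le n-1$ all terms vanish. For $i\ge n$, a nonzero term is of one of two kinds:

- $j=n-2$, so that $j-i\le-2$;
- $j=2n-4$ and $i\ge q+n+1$, so that $j-i\le n-5-q$.

If $q\ge n-4$, no term with $i\ge2$ has total degree $0$, so $\rho$ is surjective. If $q\ge n-3$, no such term has total degree $-1$ either. Then no higher differential reaches $E^{0,0}$, and $\rho$ is bijective. ∎

Let $Z\subseteq\mathbf R$ be open and closed. Since lines are connected,
$$B_Z=\{P\in B:\mathbb PP\subseteq Z\}$$
is open and closed in $B$. Choose an open set $O\subseteq\mathbf G$ with $O\cap B=B_Z$, and put
$$H^Z=\mathbb H^0(O,\mathcal K\otimes\operatorname{Sym}\mathcal Q).$$
Let $\rho^Z:W\to H^Z$ be $\rho$ followed by restriction.

All hypercohomology vanishes on open sets disjoint from $B$. The Mayer–Vietoris sequence therefore shows that $H^Z$ is independent of $O$, and that restriction gives
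$$H^{Z\sqcup Z'}=H^Z\oplus H^{Z'}. \tag{5}$$

The second hypercohomology spectral sequence is $S$-linear, and the sheaves $\mathcal H^{-i}|_O$ are supported on $B_Z$. This gives the following lemma.

**Lemma 2.2.** *The $S$-module $H^Z$ has a filtration with one graded piece for each $i$ with $0\le i\le\dim B_Z$. That piece is a subquotient of $H^i(O,\mathcal H^{-i}\otimes\operatorname{Sym}\mathcal Q)$.* ∎

**Proof of Theorem A.** By Lemma 2.1 and (5), the maps $\rho^Z$ identify $W_{\ge n-3}$ with $\bigoplus_ZH^Z_{\ge n-3}$. Let $W^Z$ be the summand corresponding to $Z$.

Let $f\in S$ be homogeneous and vanish on $Z$. As a section of $\operatorname{Sym}\mathcal Q$, it vanishes at every point of $B_Z$. Some power of $f$ therefore kills every $\mathcal H^{-i}\otimes\operatorname{Sym}\mathcal Q$ on $O$. By Lemma 2.2, a further power kills $H^Z$. So the support of $W^Z$ lies in $Z$. These supports cover $\mathbf R$, so each equals the corresponding $Z$. ∎

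**Naturality.** Let $V\to\bar V$ be a surjection, possibly the identity, with $\dim\bar V\ge2$. Suppose that it carries $K$ into $\bar K\subseteq\bigwedge^2\bar V$, and use bars for the objects attached to $(\bar V,\bar K)$.

Then $\bar{\mathbf G}\subseteq\mathbf G$ and $\bar{\mathbf R}\subseteq\mathbf R$, and there is a map of complexes $\mathcal K|_{\bar{\mathbf G}}\to\bar{\mathcal K}$. Restriction to $O\cap\bar{\mathbf G}$ gives a map $H^Z\to\bar H^{Z\cap\bar{\mathbf R}}$ compatible with the surjection $W\to\bar W$. Applying this to $Z$ and to its complement, we obtain:
$$W_q\to\bar W_q\ \text{ maps }\ W^Z_q\ \text{ onto }\ \bar W_q^{Z\cap\bar{\mathbf R}}\qquad(q\ge n-3). \tag{6}$$

**Remark 2.3.** If $B_Z$ is finite of length $\ell$, then $H^Z_q=H^0(B_Z,\operatorname{Sym}^q\mathcal Q\otimes\mathcal O(1))$, so $\dim W^Z_q=\ell(q+1)$ for $q\ge n-3$. The case $Z=\mathbf R$ is [AFRS25, Theorem 1.4].

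## 3. Tame subspaces

Fix $A\subseteq V^\vee$ of dimension $d\ge2$. Put
$$U=A^\perp,\qquad\bar V=A^\vee,\qquad\bar K=K_A,\qquad\bar S=\operatorname{Sym}\bar V .$$
Choose a splitting $V=\bar V\oplus U$, with dual splitting $V^\vee=A\oplus T$.

Let $\Lambda\subseteq A\otimes T$ be the image of $K^\perp\cap(A\wedge V^\vee)$ modulo $\bigwedge^2A$. Thus $A$ is separable exactly when $\Lambda=0$. For $0\ne a\in A$, put
$$F_a=\{b\in A:a\wedge b\in K^\perp\}.$$

### 3.1. Three lemmas

**Lemma 3.1.** *If $A$ is tame, then*
$$\Lambda\cap(F_a\otimes T)=0\quad\text{for all }0\ne a\in A. \tag{T}$$

*Proof.* This is clear in case (i). In case (ii), suppose that $\sum_{i=1}^rb_i\otimes t_i$ is a nonzero element of the intersection. We may take the $b_i\in F_a$ linearly independent, and likewise the $t_i$.

Since $A$ is isotropic or symplectic,
$$\textstyle\bigwedge^2A=(K^\perp\cap\bigwedge^2A)+b_1\wedge A .$$
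After adding an element of $A$ to $t_1$, we may therefore assume that $\omega=\sum b_i\wedge t_i$ lies in $K^\perp$.

Suppose first that all $b_i$ are proportional to $a$. Then $r=1$, and the plane $\langle a,t_1\rangle\not\subseteq A$ lies in the support of $W$. This is impossible, because $U$ kills the localization of $W$ at $a$.

So some $b_j$ is not proportional to $a$. Define a functional on $\bigwedge^2V\otimes S$ by
$$\begin{aligned}\lambda(\eta\otimes f)&=\sum_i\frac{d}{d\epsilon}\Big|_{\epsilon=0}\langle\eta,(a+\epsilon t_i)\wedge b_i\rangle\,f(a+\epsilon t_i)\\&=-\langle\eta,\omega\rangle f(a)+\sum_i\langle\eta,a\wedge b_i\rangle\,\partial_{t_i}f(a).\end{aligned}$$
The first expression shows that $\lambda$ kills the image of $\delta_3$, because $x\wedge x\wedge b_i=0$ for all $x\in V^\vee$. The second shows that it kills $K\otimes S$ and $\bigwedge^2V\otimes\mathfrak m_a^2$, where $\mathfrak m_a$ is the maximal ideal of $a$.

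Thus $\lambda$ descends to $W/\mathfrak m_a^2W$, which is killed by $U$. Choose $u\in U$ with $t_i(u)=\delta_{ij}$. Then
$$0=\lambda(\eta\otimes u)=\langle\eta,a\wedge b_j\rangle$$
for all $\eta$, a contradiction. ∎

The next lemma is standard.

**Lemma 3.2.** *Let $R$ be a polynomial ring in $d\ge2$ variables, and let $s\ge1$. If $M=\operatorname{coker}(R(-1)^p\to R^s)$ has finite length, then $p\ge s+d-1$ and $M_q=0$ for $q\ge s$.*

*Proof.* The ideal of maximal minors has height $d$, and its height is at most $p-s+1$. This gives the inequality.

The Buchsbaum–Rim complex $C_\bullet$ of $\mathcal O(-1)^p\to\mathcal O^s$ is exact on $\mathbb P^{d-1}$ [Ei, A2.6]. For $i\ge2$, its term $C_i$ is a sum of copies of $\mathcal O(-s-i+1)$. For $q\ge s$ we have $H^{i-1}(C_i(q))=0$ for all $i\ge2$. Hence $H^0(C_1(q))\to H^0(C_0(q))$ is surjective. ∎

Call $K$ *split* if $K=\bar K\oplus K^1\oplus K^2$ with $K^1\subseteq\bar V\otimes U$ and $K^2\subseteq\bigwedge^2U$. In this case $\Lambda$ is the annihilator of $K^1$ in $A\otimes T$. Moreover
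$$W_q=\bigoplus_{i+j=q+2}W_{(i,j)},$$
where $i$ and $j$ are the total degrees in $\bar V$ and $U$.

**Lemma 3.3.** *Let $K$ be split.*

1. $\bigoplus_iW_{(i,0)}=W(A)$ *and* $\bigoplus_jW_{(0,j)}=W(U,K^2)$.
2. $W_{(i,j)}=U^{j-1}W_{(i,1)}$ *for* $i,j\ge1$.
3. *The $\bar S$-module $\bigoplus_iW_{(i,1)}$, with $W_{(i,1)}$ in degree $i-1$, is the cokernel of the map*
$$\phi:\bar K\otimes U\otimes\bar S(-1)\longrightarrow\big((\bar V\otimes U)/K^1\big)\otimes\bar S=\Lambda^\vee\otimes\bar S$$
*induced by $\delta_2$. It has finite length if* (T) *holds.*

*Proof.* Part 1 follows from the presentation of $W$.

For part 2, the relation $\delta_3(v\wedge u\wedge u')=0$ in $W$ gives $\bar V\cdot\bigwedge^2U\subseteq U\cdot(\bar V\wedge U)$. So for $i\ge1$ only the generators in $\bigwedge^2\bar V$ and $\bar V\wedge U$ are needed, and the claim follows.

For part 3, the part of $V\otimes S$ of $U$-degree one is $(\bar V\otimes U\bar S)\oplus(U\otimes\bar S)$. The map $\delta_1$ sends the second summand isomorphically onto $U\bar S$. Projection to the first summand therefore identifies the part of $\ker\delta_1$ of $U$-degree one with $\bar V\otimes U\otimes\bar S$. The relations coming from $K$ are $K^1\otimes\bar S$ and $\delta_2(\bar K\otimes\bar S)\otimes U$. This gives the presentation.

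At a point $0\ne a\in A$, the annihilator of $\delta_2(\bar K)(a)\subseteq\bar V$ is $F_a$. So the cokernel of $\phi(a)$ is dual to $\Lambda\cap(F_a\otimes T)$. ∎

### 3.2. Proof of Theorem B(a)

Let $A$ be tame, and fix $q\ge n-3$.

**Step 1: a degeneration.** Let $g_z$ act as the identity on $\bar V$ and as multiplication by $z$ on $U$. Choose a basis $(k_\nu)$ of $K$ adapted to the filtration
$$K\ \supseteq\ K\cap(U\wedge V)\ \supseteq\ K\cap\textstyle\bigwedge^2U .$$
Divide each $g_zk_\nu$ by the largest possible power of $z$. The resulting polynomial vectors $k_\nu(z)$ are linearly independent for every $z\in\mathbb C$. Let $K_z$ be their span.

Then $K_z=g_zK$ for $z\ne0$, and $K_0=\bar K\oplus K^1\oplus K^2$ is split. Here $K^1$ is the projection of $K\cap(U\wedge V)$ to $\bar V\otimes U$. The annihilator of $K\cap(U\wedge V)$ is $K^\perp+\bigwedge^2A$, so the annihilator of $K^1$ in $A\otimes T$ is $\Lambda$.

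Put $K'=\bar K\oplus K^1\subseteq K_0$. All the $K_z$, and also $K'$, have the same $\bar K$ and the same $\Lambda$. By Lemma 3.1 they all satisfy (T).

**Step 2: the part inside $A$ stays isolated.** Let $\mathcal B\subseteq\mathbf G\times\mathbb A^1$ be the zero scheme of the $k_\nu(z)$. It meets $\bar{\mathbf G}\times\mathbb A^1$ in $\bar B\times\mathbb A^1$.

Let $\mathcal I$ be the ideal of $\bar{\mathbf G}$ in $\mathbf G$, so that $(\mathcal I/\mathcal I^2)(1)=\mathcal Q|_{\bar{\mathbf G}}\otimes U$. The $k_\nu(z)$ with $k_\nu(0)\in K^1$ are sections of $\mathcal I(1)$. Their classes modulo $\mathcal I^2$ are independent of $z$ and are given by
$$K^1\subseteq\bar V\otimes U\longrightarrow\mathcal Q\otimes U .$$
At $P\in\bar B$, the cokernel of this map is dual to $\Lambda\cap(P\otimes T)$. This vanishes by (T), since $P\subseteq F_a$ for $0\ne a\in P$.

By Nakayama's lemma, the ideal of $\mathcal B$ contains $\mathcal I$ near $\bar B\times\mathbb A^1$. Hence $\bar B\times\mathbb A^1$ is open and closed in $\mathcal B$.

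Next suppose that $0\ne a\in A$ and $a\wedge x\in K_z^\perp$. Then $a\otimes(x\bmod A)$ lies in $\Lambda\cap(F_a\otimes T)$, so $x\in A$. Thus the lines parametrized by the closed set $B(K_z)\setminus\bar B$ do not meet $\mathbb PA$. It follows that, for every $z$,
$$Z:=\bar{\mathbf R}=\mathbf R(K_z)\cap\mathbb PA$$
is open and closed in $\mathbf R(K_z)$, and $B_Z=\bar B$. The same conclusions hold for $K'$, by starting with $K'$ in place of $K$.

**Step 3: semicontinuity.** Form the Koszul complex of the $k_\nu(z)$ on $\mathbf G\times\mathbb A^1$, tensor it with $\operatorname{Sym}^q\mathcal Q$, and let $M$ be its $\mathbb H^0$.

The proof of Lemma 2.1 applies, with every $E_1$ term tensored with $\mathbb C[z]$. So $M$ is the cokernel (3) formed over $\mathbb C[z]$. In particular, $M$ is finitely generated, and restriction gives
$$M/(z-c)M=W_q(V,K_c)\qquad\text{for every }c\in\mathbb C .$$

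By Step 2 and Mayer–Vietoris, $M=M_1\oplus M_2$. The summands correspond to $\bar B\times\mathbb A^1$ and to its complement in $\mathcal B$. Restriction to $z=c$ respects this decomposition, so
$$M_1/(z-c)M_1=W_q^Z(V,K_c).$$

For $c\ne0$, the map $g_c$ identifies this space with $W^Z_q(V,K)$. The fibre dimension of the finitely generated module $M_1$ is upper semicontinuous. Together with two applications of (6), this gives
$$\dim W(A)_q\le\dim W^Z_q(V,K)\le\dim W^Z_q(V,K_0)\le\dim W^Z_q(V,K').$$
The first inequality comes from the surjection that we want to prove bijective. Writing $W'=W(V,K')$, it remains to show that
$$\dim (W')^Z_q\le\dim W(A)_q. \tag{7}$$

**Step 4: the split module.** Let $s=\dim\Lambda$.

*Suppose $s=0$.* By Lemma 3.3, $W'_q=W(A)_q\oplus W_q(U,0)$. If $\dim U\le1$, the second summand is zero and (7) follows. Otherwise apply (6) to the projection $(V,K')\to(U,0)$. Since $Z\cap\mathbb PT=\emptyset$, the space $(W')^Z_q$ lies in the kernel of $W'_q\to W_q(U,0)$. This gives (7).

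*Suppose $s\ge1$.* We are then in case (ii), so $\dim\bar K\le1$. The matrix $\phi$ has $s$ rows and at most $n-d$ columns. Lemmas 3.2 and 3.3 give
$$n\ge s+2d-1,\qquad\text{and}\qquad W'_{(i,j)}=0\ \text{ for }i>s,\ j\ge1 .$$
Consider the remaining pieces with $j\ge1$ and $i+j=q+2\ge n-1$.

- If $1\le i\le s$, then $W'_{(i,j)}\subseteq U^{j-1}W'$, and $j-1\ge n-2-s\ge2d-3$.
- If $i=0$, then $W'_{(0,j)}\subseteq U^qW'$, and $q\ge n-3\ge2d-3$.

So every piece of $W'_q$ with $j\ge1$ lies in $U^{2d-3}W'$.

Now consider $H^Z$ for the subspace $K'$. By Step 2, the sheaves $\mathcal H^{-i}|_O$ are killed by $\mathcal I$. Elements of $U$ are sections of $\mathcal I\mathcal Q$, so they act as zero on $\mathcal H^{-i}\otimes\operatorname{Sym}\mathcal Q$ over $O$. Since $\dim\bar B\le2d-4$, Lemma 2.2 gives
$$U^{2d-3}H^Z=0 .$$
The map $\rho^Z$ is $S$-linear on all of $W'$. It therefore kills every piece of $W'_q$ with $j\ge1$. Hence $(W')^Z_q$ is a quotient of $W'_{(q+2,0)}=W(A)_q$. This proves (7). ∎

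### 3.3. Proof of Theorem B(b)

By (a), the $Z_t=\mathbb PA_t$ are the connected components of $\mathbf R$. By (6), $W^{Z_s}$ maps to zero in $W(A_t)$ for $s\ne t$. Bijectivity for $q\ge n-3$ now follows from Theorem A and part (a).

For surjectivity in degree $n-4$ we may assume $n\ge4$ and $k\ge2$. Then $n-4\ge\dim A_t-3$ for all $t$. Apply Lemma 2.1 to $(A_t^\vee,K_{A_t})$. By naturality, the surjection $W_{n-4}\to W(A_t)_{n-4}$ factors through $H^{Z_t}_{n-4}$. Finally, $W_{n-4}\to\bigoplus_tH^{Z_t}_{n-4}$ is surjective by Lemma 2.1 and (5). ∎

**Remark 3.4.** Theorem A cannot be deduced from a general regularity bound. Let $\mathfrak a\subseteq\bar S$ be an ideal generated by quadrics, and let $\mathfrak m$ be the irrelevant ideal. Take $U$ to be a copy of $\bar V$, and take $K=\bigwedge^2\bar V\oplus K^1$, where $K^1\subseteq\bar V\otimes U$ is the preimage of $\mathfrak a_2$.

By Lemma 3.3, the part of $W$ of $U$-degree zero vanishes, and the part of $U$-degree one is $(\mathfrak m^2/\mathfrak a)(2)$. The minimal $\bar S$-resolution of the latter is the lowest $U$-strand of the minimal resolution of $W$. Hence $\operatorname{reg}W\ge\operatorname{reg}\mathfrak a-3$. By Koh's examples [Ko], this can be doubly exponential in $n$.

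## 4. Kähler and quasi-projective groups

For a finitely generated group $G$, put $W(G)=W(V,K)$, where $V=H_1(G,\mathbb C)$ and $K^\perp$ is the kernel of the cup product on $\bigwedge^2H^1(G,\mathbb C)$. Let $\mathsf B=(G'/G'')\otimes\mathbb C$ be the Alexander invariant. It is a finitely generated $\mathbb C[G_{\rm ab}]$-module.

Kähler groups are 1-formal [DGMS]. We use two further known results.

**(F1)** ([PS04]; [DPS, Theorem 5.6].) Let $G$ be 1-formal. Identify the completion of $\mathbb C[G_{\rm ab}]$ at the augmentation ideal with $\widehat S$, by $x\mapsto e^x$. Then $\widehat{\mathsf B}\cong\widehat{W(G)}$ as $\widehat S$-modules, and $\theta_{q+2}(G)=\dim W_q(G)$ for $q\ge0$.

**(F2)** ([Ar]; [DPS, Theorems A and C].) Let $X$ be as in Theorem C. Then:

- $X$ has finitely many pencils.
- With $A_f=f^*H^1(C_f,\mathbb C)$, the map $f\mapsto\mathbb PA_f$ is a bijection from pencils to the irreducible components of $\mathbf R$.
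- For general $a\in A_f$, the first cohomology of $(H^\bullet(X,\mathbb C),a\cup)$ has dimension $-\chi(C_f)$.

The following proposition supplies the annihilation condition in (ii).

**Proposition 4.1.** *Let $G$ be a finitely generated 1-formal group, and let $N\trianglelefteq G$ be finitely generated as a group. Let $U\subseteq V$ be the span of the image of $N$. Then $U$ annihilates the localization of $W=W(G)$ at every nonzero point of $U^\perp$.*

*Proof.* Let $J\subseteq\mathbb C[G_{\rm ab}]$ be the ideal generated by the elements $x-1$ with $x\in N$. Let $D\subseteq\mathsf B$ be the submodule spanned by the image of $N\cap G'$. For $x\in N$ and $y\in G'$, the element $(x-1)\cdot y$ is the class of the commutator $[x,y]$. Hence $J\mathsf B\subseteq D$, and $D/JD$ is a quotient of
$$\big((N\cap G')/[N,N\cap G']\big)\otimes\mathbb C .$$

Since $N'\subseteq N\cap G'$, the group $N/[N,N\cap G']$ is nilpotent. It is finitely generated, so all its subgroups are finitely generated. Therefore $D/JD$ is finite-dimensional.

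Writing $\mathbb V(J)$ for the zero set of $J$, we have
$$\operatorname{Supp}(J\mathsf B/J^2\mathsf B)=\operatorname{Supp}(J\mathsf B)\cap\mathbb V(J)\subseteq\operatorname{Supp}(D)\cap\mathbb V(J)=\operatorname{Supp}(D/JD).$$
Thus $J\mathsf B/J^2\mathsf B$ is finite-dimensional too.

In $\widehat S$, the element $e^x-1$ is a unit multiple of $x$. So $J$ generates the ideal $U\widehat S$. By (F1) and exactness of completion, the graded module $UW/U^2W$ is finite-dimensional. Its localization at any $a\ne0$ therefore vanishes. If $a\in U^\perp$, then $U\subseteq\mathfrak m_a$, and Nakayama's lemma gives $UW_{\mathfrak m_a}=0$. ∎

**Proof of Theorem C.** Let $f:X\to C$ be a pencil, and put $d=b_1(C)$.

*The subspace $A_f$ is isotropic or symplectic.* If $C$ is not compact, then $H^2(C)=0$ and $A_f$ is isotropic.

If $C$ is compact, the cup product on $A_f$ is the intersection form times $f^*[\mathrm{pt}]$. This class is nonzero. Indeed, if it vanished, the cohomology group in (F2) would have dimension at least $d-1$, whereas $-\chi(C)=d-2$. So $A_f$ is symplectic.

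In both cases $W(A_f)=W(\pi_1C)$.

*The subspace $A_f$ is tame.* Over the complement $C^\circ$ of a suitable finite set, $X^\circ=f^{-1}(C^\circ)\to C^\circ$ is a topological fibre bundle. Its fibre $F$ is connected and has finitely generated fundamental group. Since $\pi_1(X^\circ)\to G$ is surjective, the image $N$ of $\pi_1(F)$ is a finitely generated normal subgroup of $G$.

We claim that the classes in $H^1(X,\mathbb C)$ that vanish on $N$ are exactly those of $A_f$. Classes in $A_f$ clearly vanish on $N$. Conversely, if $\alpha$ vanishes on $N$, then $\alpha|_{X^\circ}=f^*\beta$ for some $\beta\in H^1(C^\circ,\mathbb C)$.

For $c\in C\setminus C^\circ$, choose a small holomorphic disc in $X$ that meets $f^{-1}(c)$ exactly at its centre. Its boundary is null-homologous in $X$ and maps to a positive multiple of the loop around $c$. So $\beta$ vanishes on this loop. Hence $\beta$ extends to $C$. As $H^1(X)\to H^1(X^\circ)$ is injective, $\alpha\in A_f$. This proves the claim.

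By Proposition 4.1, $A_f$ satisfies (ii).

*Conclusion.* By (F2), $\mathbf R$ is the union of the $\mathbb PA_f$. Each is a reduced connected component, so $\mathbf R$ is reduced. Theorem B(b) and (F1) give
$$\theta_q(G)=\sum_f\dim W(A_f)_{q-2}=\sum_f\theta_q(\pi_1C_f)\qquad\text{for }q-2\ge b_1(G)-3 .$$

For the explicit formula, the Koszul complex gives
$$\dim W_{q-2}(\mathbb C^d,0)=(q-1)\binom{d+q-2}{q}.$$
The module $W(\mathbb C^d,0)=\ker\delta_1$ is torsion-free. Imposing one nonzero relation of degree $0$ therefore lowers this dimension by $\binom{d+q-3}{q-2}$. ∎

## 5. Below degree n−3

**Proof of Theorem D(a).** Put $c=\binom n2-m=\dim K^\perp$. The case $c=0$ is trivial, so assume $c\ge1$, which forces $n\ge4$.

The module $W$ has a linear presentation with $c$ generators. So (1) and Lemma 3.2 give $q(n,m)\le\min\{n-3,c\}$.

For the lower bound, suppose first that $c\le n-3$. Choose independent vectors $a_1,a_2,t_0,\dots,t_c\in V^\vee$, and let
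$$K^\perp=\langle a_1\wedge t_{i-1}+a_2\wedge t_i:1\le i\le c\rangle .$$
Every nonzero element of $K^\perp$ has rank $4$, so $\mathbf R=\emptyset$.

To show that $W_{c-1}\neq0$, we may pass to a quotient of $V$ and assume that these vectors form a basis of $V^\vee$. Then $K$ is split for $A=\langle a_1,a_2\rangle$ and $T=\langle t_0,\dots,t_c\rangle$. The map $\phi$ of Lemma 3.3 is a $c\times(c+1)$ matrix of linear forms in two variables. In degree $c-1$, its cokernel has dimension at least
$$c^2-(c+1)(c-1)=1 .$$

Now suppose that $c>n-3$. Take the example above of codimension $n-3$, and choose a general $m$-dimensional subspace of it. This subspace is still base point free, because $m>\dim\mathbf G$. Its Koszul module surjects onto one that is nonzero in degree $n-4$. ∎

For part (b) we push a self-dual bundle forward along a finite linear projection, in the spirit of [ES].

**Proof of Theorem D(b).** Put $e=\dim\mathbf G=2n-4$. Since $K$ is base point free, we can write $K=L\oplus\mathbb Ct$ with $L$ base point free of dimension $e+1$. Then $L$ defines a finite flat morphism $\pi:\mathbf G\to\mathbb P^e$. Put
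$$\mathcal E=\operatorname{Sym}^{n-4}\mathcal Q,\qquad\mathcal F=\pi_*\mathcal E .$$

By (4), the bundle $\mathcal E(r)$ has only $H^0$ for $r\ge0$, no cohomology for $1-e\le r\le-1$, and only $H^e$ for $r\le-e$. By Horrocks' criterion, $\mathcal F$ is a sum of line bundles. The vanishing of $H^0(\mathcal F(-1))$ and $H^e(\mathcal F(1-e))$ then gives
$$\mathcal F\cong\mathcal O^h\oplus\mathcal O(-1)^{h'},\qquad h=h^0(\mathcal E)=\binom{2n-5}{n-4}.$$

The alternating form $\mathcal Q\otimes\mathcal Q\to\mathcal O(1)$ induces a perfect pairing
$$\langle\ ,\ \rangle:\mathcal E\otimes\mathcal E\to\mathcal O(n-4).$$
It is skew-symmetric because $n-4$ is odd.

Since $\omega_{\mathbf G}=\mathcal O(-n)$, the relative dualizing sheaf is $\omega_\pi=\mathcal O(n-3)$. So the pairing takes values in $\omega_\pi(-1)$. Compose it with the trace $\operatorname{tr}:\pi_*\omega_\pi\to\mathcal O$. Duality for the finite flat map $\pi$ shows that the result is an isomorphism
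$$\mathcal F(1)\cong\mathcal F^\vee=\mathcal O^h\oplus\mathcal O(1)^{h'}.$$

Consider the induced map
$$H^0(\mathcal E(1))=\operatorname{Hom}(\mathcal F,\mathcal O)\longrightarrow H^0(\mathcal E)^\vee,\qquad w\longmapsto\operatorname{tr}\langle w,-\rangle .$$
By the splitting of $\mathcal F$, it is surjective with kernel
$$H^0(\mathcal O(1)^{h'})=L\cdot H^0(\mathcal F^\vee(-1))=L\cdot H^0(\mathcal E).$$
By (3), it therefore identifies $W_{n-4}(V,L)$ with $H^0(\mathcal E)^\vee$.

It follows that $W_{n-4}(V,K)$ is the cokernel of the map $H^0(\mathcal E)\to H^0(\mathcal E)^\vee$ given by the bilinear form
$$(x,y)\longmapsto\operatorname{tr}\big(t\,\langle x,y\rangle\big).$$
This form is skew-symmetric, so its rank is even. Hence $\dim W_{n-4}\equiv h\pmod2$.

Now let $n=2^k+1\ge5$. The numbers $n-4=2^k-3$ and $n-1=2^k$ add in base $2$ without carries. By Kummer's theorem $h$ is odd, so $W_{n-4}\neq0$. If instead $\mathbf R\ne\emptyset$, then $W_q\ne0$ for all $q\ge0$, since $W$ is generated in degree $0$ and has infinite length. ∎

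The argument says nothing about the generic vanishing conjecture when $n-1$ is not a power of $2$.

## References

- **[AFPRW19]** M. Aprodu, G. Farkas, Ş. Papadima, C. Raicu, J. Weyman, *Koszul modules and Green's conjecture*, Invent. Math. 218 (2019), 657–720.
- **[AFPRW22]** M. Aprodu, G. Farkas, Ş. Papadima, C. Raicu, J. Weyman, *Topological invariants of groups and Koszul modules*, Duke Math. J. 171 (2022), 2013–2046.
- **[AFRS24]** M. Aprodu, G. Farkas, C. Raicu, A. Suciu, *Reduced resonance schemes and Chen ranks*, J. Reine Angew. Math. 814 (2024), 205–240.
- **[AFRS25]** M. Aprodu, G. Farkas, C. Raicu, A. Suciu, *The effective Chen ranks conjecture*, arXiv:2512.10160.
- **[AFRS26]** M. Aprodu, G. Farkas, C. Raicu, A. Suciu, *Suciu's Conjecture on hyperplane arrangements*, arXiv:2610.06683.
- **[Ar]** D. Arapura, *Geometry of cohomology support loci for local systems I*, J. Algebraic Geom. 6 (1997), 563–597.
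- **[CS]** D. Cohen, H. Schenck, *Chen ranks and resonance*, Adv. Math. 285 (2015), 1–27.
- **[DGMS]** P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, *Real homotopy theory of Kähler manifolds*, Invent. Math. 29 (1975), 245–274.
- **[DPS]** A. Dimca, Ş. Papadima, A. Suciu, *Topology and geometry of cohomology jump loci*, Duke Math. J. 148 (2009), 405–457.
- **[Ei]** D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.
- **[ES]** D. Eisenbud, F.-O. Schreyer, with an appendix by J. Weyman, *Resultants and Chow forms via exterior syzygies*, J. Amer. Math. Soc. 16 (2003), 537–579.
- **[Ko]** J. Koh, *Ideals generated by quadrics exhibiting double exponential degrees*, J. Algebra 200 (1998), 225–245.
- **[PS04]** Ş. Papadima, A. Suciu, *Chen Lie algebras*, Int. Math. Res. Not. 2004, 1057–1086.
- **[PS15]** Ş. Papadima, A. Suciu, *Vanishing resonance and representations of Lie algebras*, J. Reine Angew. Math. 706 (2015), 83–101.
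- **[RV]** C. Raicu, K. VandeBogert, *Stable sheaf cohomology on flag varieties*, arXiv:2306.14282.
- **[Vo]** C. Voisin, *Green's generic syzygy conjecture for curves of even genus lying on a K3 surface*, J. Eur. Math. Soc. 4 (2002), 363–404.
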